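\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Fact}[Theorem]{Fact}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\mld}{mld}\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\ord}{ord}
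\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\Div}{div}
\newcommand{\hvol}{\widehat{\vol}}

\title{A Polynomial Bound in the Birkar--Shokurov Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Birkar and Shokurov conjectured that through every point of the base of a $d$-dimensional $\eps$-log canonical Fano type contraction there passes a Cartier divisor whose pullback has log canonical threshold at least $\delta(d,\eps)>0$. We prove that one can take $\delta=c\,\eps^K$, where $c$ and $K$ depend only on $d$. No restriction is placed on the singularities of the base or on the coefficients of the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the size of the constant in the following conjecture, see \cite[Conjecture 1.3]{Ch2}.

\begin{Conjecture}[Birkar--Shokurov]\label{conj}
Given $d$ and $\eps>0$, there is $\delta=\delta(d,\eps)>0$ with the following property. Let $(X,B)$ be an $\eps$-lc pair of dimension $d$, and let $f\colon X\to Z$ be a contraction with $\dim Z>0$, such that $X$ is of Fano type over $Z$ and $-(K_X+B)$ is nef over $Z$. Then every closed point $z\in Z$ lies on an effective Cartier divisor $H$, defined near $z$, for which $(X,B+\delta f^*H)$ is lc over a neighborhood of $z$.
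\end{Conjecture}

Two special cases show its scope. If $Z$ is a curve, it is the statement to which the conjectures of M\textsuperscript{c}Kernan and Shokurov on the singularities of the base of a Fano fibration reduce, see \cite[\S9]{Bi4}. If $f$ is the identity, it says that the maximal ideal of an $\eps$-lc singularity has log canonical threshold at least $\delta$.

We work over $\bC$ and follow \cite{KM} for the language of the Minimal Model Program. A \emph{contraction} is a projective morphism of normal varieties with $f_*\cO_X=\cO_Z$. The variety $X$ is \emph{of Fano type} over $Z$ if $-(K_X+\Theta)$ is ample over $Z$ for some klt pair $(X,\Theta)$. A \emph{divisor over} $X$ is always prime, and we identify it with its valuation. Its log discrepancy is denoted by $A_{X,B}(E)$, and a pair is $\eps$-lc if all these numbers are at least $\eps$. For a closed point $x$, the minimum of $A_X(E)$ over the divisors with center $x$ is $\mld_x(X)$.

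\medskip

Alexeev and Borisov \cite{AB} proved M\textsuperscript{c}Kernan's conjecture for toric varieties and asked whether $\delta$ can be taken to be a power of $\eps$. In the toric setting this is now well understood. B.~Chen \cite{Ch1}, following Birkar and Y.~Chen \cite{BC}, found the optimal order $\eps^{2^r}$ for fibrations of relative dimension $r$. Ambro \cite{Am1,Am2} proved the toric case of Conjecture~\ref{conj} with an explicit bound.

Without the toric assumption, Birkar \cite{Bi4} settled the case when $Z$ is a curve. B.~Chen \cite{Ch2} settled the case when $Z$ is a surface, obtaining the bound $\eps^2/24$ for surface singularities. He also showed that Conjecture~\ref{conj} is equivalent to Shokurov's conjecture on the boundedness of klt complements. The existence of $\delta$ in general was recently proved in the preprint \cite{OA}. That proof argues by contradiction along a sequence of examples, and gives no rate of decay for $\delta$ as $\eps\to0$.

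Our main result is that the decay is polynomial. The lower bound on the log discrepancies is needed only over the point $z$.

\begin{Theorem}\label{thm:main}
For every $d$ there are $c>0$ and $K>0$ with the following property. Let $(X,B)$ be an lc pair of dimension $d$ with real coefficients, and let $f\colon X\to Z$ be a contraction with $\dim Z>0$, such that $X$ is of Fano type over $Z$ and $-(K_X+B)$ is nef over $Z$. Let $z\in Z$ be a closed point and $0<\eps\le1$. Assume that $A_{X,B}(E)\ge\eps$ for every divisor $E$ with center in $f^{-1}(z)$. If $H$ is defined by a general element of $\fm_z$, then
\[
(X,\;B+c\,\eps^K f^*H)
\]
is lc over a neighborhood of $z$.
\end{Theorem}

The toric examples show that nothing better than a power of $\eps$ is possible. We do not determine the best exponent. Theorem~\ref{thm:main} is deduced from an inequality between two basic invariants of a singularity.

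\begin{Theorem}\label{thm:local}
For every $n\ge1$ there are $c>0$ and $K>0$ such that for every closed point $x$ of an $n$-dimensional klt variety $X$,
\[
\lct(X;\fm_x)\ \ge\ c\cdot\min\{1,\mld_x(X)\}^K.
\]
\end{Theorem}

The multiplicity and the Cartier index of $X$ are arbitrary. So is the local volume of its index one cover, and this is the main source of difficulty.

We use no result of \cite{OA}, but we owe to it the idea of combining the index one cover, stable degeneration, and the subfields obtained by cutting off the directions of small log discrepancy. Imposing one relation at a time on a valuation also appears there and, for toric varieties, in \cite{Am2}. Producing a divisor of small log discrepancy by the box principle is the method of \cite{AB}. The main new step is Proposition~\ref{prop:move}, which moves a valuation at a controlled cost by counting sections.

\section{Proofs of the main results}

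The letters $C,c,K$ denote positive constants that depend only on the dimension and may change from line to line. A \emph{divisorial valuation} is a positive rational multiple of a divisor, and log discrepancies are extended by homogeneity.

\subsection{Known facts and three lemmas}

By a \emph{CY function} on a normal projective variety $W$ we mean the log discrepancy function $b$ of a generalized sub-pair $(W,B+M)$, in the sense of \cite{BZ}, with rational data and $K_W+B+M\sim_\bQ0$. Thus $M$ is the trace of a nef $\bQ$-divisor on a higher model, and $B$ may have negative coefficients. This notion depends only on the function field. We say that $b$ is \emph{effective on} $W$ if $b\le1$ on the prime divisors of $W$, that is, $B\ge0$.

Suppose that $W$ is $\bQ$-factorial. The negativity lemma gives $b(u)\le A_W(u)-u(B)$. If $b$ is effective and $L$ is nef and big, there is a $\bQ$-divisor $D$ with
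\begin{equation}\label{eq:member}
0\le D\sim_\bQ L-K_W,\qquad u(D)\ge A_W(u)-b(u)\quad\text{for all }u.
\end{equation}
Indeed, take an effective member of $M+L$ on a high model, push it down and add~$B$.

\begin{Fact}[{\cite{BCHM}, \cite[\S2]{Bi1}}]
On a $\bQ$-factorial variety of Fano type one can run a terminating MMP for any divisor, and nef divisors are semiample. Fano type is preserved by these programs and by contractions. Given a klt log Calabi--Yau structure with effective boundary, possibly generalized, any finite set of exceptional divisors of log discrepancy at most $1$ can be extracted on a $\bQ$-factorial model. If these log discrepancies are less than $1$, the model is of Fano type. A terminalization is of Fano type as well.
\end{Fact}

\begin{Fact}[Birkar]\label{fact:B}
Fix the dimension and $\eps>0$.
\begin{enumerate}
\item[(a)] $\eps$-lc Fano varieties form a bounded family \cite{Bi2}.
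\item[(b)] If $W$ is $\eps$-lc with $-K_W$ nef and big, and $0\le D\sim_\bQ-K_W$, then $\lct(W;D)$ is bounded away from zero \cite{Bi2}.
\item[(c)] If $W$ is projective and $\eps$-lc, $N\ge0$ is nef and big with nonzero coefficients at least $\eps$, and $N-K_W$ is pseudo-effective, then $|\lfloor mN\rfloor|$ is birational for a bounded $m$ \cite[Theorem 1.1]{Bi3}.
\item[(d)] If $W$ is $\eps$-lc and $W\to T$ is a contraction with $-K_W$ ample over $T$, then the multiplicities of the fibers over codimension one points are bounded \cite[Theorem 1.1]{Bi4}.
\end{enumerate}
\end{Fact}

\begin{Fact}[{\cite[Theorem 1.4]{Fi}}]\label{fact:cbf}
Let $W\to T$ be a contraction of projective varieties. Let $b$ be a CY function on $W$ that is effective and positive over the generic point of $T$. Then the \emph{discriminant}
\[
b_T(w)=\min\{b(u): u\text{ divisorial},\ u|_{\bC(T)}=w\}
\]
is a CY function on $T$.
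\end{Fact}

If $b$ is effective on $W$, then clearly $b_T$ is effective on $T$.

For a valuation $u$ centered at a closed point of a $k$-dimensional klt pair, write $\fa_m(u)=\{f:u(f)\ge m\}$ and let $\vol(u)$ be the multiplicity of this graded family. The \emph{local volume} is $\hvol=\inf_u A(u)^k\vol(u)$. Multiplicities of graded families can be computed from colengths or from Samuel multiplicities \cite{Cu}. Thresholds of ideals are taken at the given point.

\begin{Fact}\label{fact:vol}
\begin{enumerate}
\item[(a)] $\hvol\le\lct(\fc_\bullet)^k\operatorname{mult}(\fc_\bullet)$ for every graded family of ideals of finite colength \cite{Liu}.
\item[(b)] $\lct(\fa+\fb)\le\lct(\fa)+\lct(\fb)$, by the summation formula for multiplier ideals \cite{Ta}; see also \cite{XZ1}.
\item[(c)] The local volume is computed by a quasi-monomial valuation, unique up to scaling. Its graded ring is finitely generated and defines a klt cone. The grading valuation on the cone has the same log discrepancy and computes the local volume of the cone. Nearby rational valuations in the same simplex have the same graded ring. See \cite{LX,XZ1,XZ2} and the references there.
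\end{enumerate}
\end{Fact}

The next two lemmas are proved by Birkar's device of passing to an $\eps/2$-lc threshold.

\begin{Lemma}\label{lem:lift}
For $0<\eps\le1$ there is $\delta(\eps)>0$, depending also on $\dim W$, with the following property. In Fact~\ref{fact:cbf}, suppose that $W$ is of Fano type and $b_T(w)<\delta(\eps)$ for a divisor $w$ over $T$. Then some divisor $u$ over $W$ that restricts to a positive multiple of $w$ has $b(u)<\eps$.
\end{Lemma}

\begin{proof}
There is nothing to prove if $\dim W=\dim T$. Otherwise take a $\bQ$-factorial terminalization of $W$ and run a $K$-MMP over $T$. The hypotheses are preserved, and discriminants compose. By induction on the relative dimension we may therefore assume that $W\to T$ is a terminal Mori fiber space.

Suppose $b(u)\ge\eps$ for all divisors $u$ lying over $w$, and write $u|_{\bC(T)}=m_uw$. We work over a small neighborhood $U$ of the generic point of $w$ on a smooth model of $T$, and take a log resolution $W'\to U$ on which the nef part descends. Let $t$ be the largest number such that $b'(u)=b(u)-tm_u\ge\eps/2$ for all $u$ over $w$. Equality holds for a fiber component $u_0\subset W'$, so $b_T(w)\ge t\ge\eps/(2m_{u_0})$.

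In the boundary defining $b'$ on $W'$, strictly increase to values in $[0,1)$ the coefficients of the other fiber components and of the horizontal divisors exceptional over $W$. We get a generalized klt pair whose log canonical class over $U$ is an effective divisor supported exactly on these divisors. An MMP with scaling contracts exactly these: the horizontal ones because they are exceptional on the generic fiber, and then the vertical ones because they do not support a whole fiber.

The resulting $W''\to U$ has the same generic fiber as $W$, and its fiber over $w$ has the single component $u_0$. After shrinking $U$, it is an $\eps/2$-lc Mori fiber space. Fact~\ref{fact:B}(d) bounds $m_{u_0}$.
\end{proof}

\begin{Lemma}\label{lem:compare}
Let $b,b'$ be effective CY functions on a projective variety $W$ of Fano type, with $b\ge\eps$ on all divisors over $W$, where $0<\eps\le1$. Then $(1-s)b+sb'\ge0$ for some $s>0$ depending only on $\eps$ and $\dim W$.
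\end{Lemma}

\begin{proof}
Take the largest $s\le1$ for which $b''=(1-s)b+sb'\ge\eps/2$ on all divisors. We may assume $s<1/4$. Then $b''(u)=\eps/2$ for some divisor $u$, and $b'(u)<0$. Extract $u$ and run a $(-K)$-MMP. On the resulting $W'$ both $b'$ and $b''$ are effective. So $W'$ is $\eps/2$-lc, $-K_{W'}$ is nef and big, and $A_{W'}(u)\le1$. By \eqref{eq:member} with $L=-K_{W'}$ and Fact~\ref{fact:B}(b), $b'(u)\ge-C_\eps$. Hence $\eps/2\ge3\eps/4-sC_\eps$.
\end{proof}

\begin{Lemma}\label{lem:izumi}
On a klt germ of dimension $k$, let $u$ be a valuation centered at the closed point with $A(u)<\infty$, and let $0\ne f\in\fm$. For $0<s\le1$,
\[
\hvol\le k2^k\,s\,\vol(u)\,\bigl(A(u)+\lct(f)u(f)/s\bigr)^k .
\]
If $u$ computes $\hvol$, then $\lct(f)\ge cA(u)/u(f)$.
\end{Lemma}

The second statement is Zhuang's uniform Izumi inequality \cite{Zh}.

\begin{proof}
Put $\sigma=u(f)/s$ and $\fc_m=\sum_{i\ge0} f^i\fa_{m-i\sigma}(u)$. Then
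\[
(f^{\lceil m/\sigma\rceil})+\fa_m(u)\subset\fc_m\subset(f^{\lceil m/2\sigma\rceil})+\fa_{m/2}(u).
\]
The first inclusion gives $\operatorname{mult}(\fc_\bullet)\le(1-(1-s)^k)\vol(u)\le ks\vol(u)$. The second, with Fact~\ref{fact:vol}(b), gives $\lct(\fc_\bullet)\le2\sigma\lct(f)+2A(u)$. Now apply Fact~\ref{fact:vol}(a). For the second statement take $s=1/(k4^k)$.
\end{proof}

\subsection{The cone, and the plan of the proof}

Let $x\in X$ be as in Theorem~\ref{thm:local}, with $X$ affine. Let $\Spec R$ be its index one cover, with cyclic Galois group $G$. Write $R=\bigoplus R_\chi$ for the decomposition into characters, so $R_0=\cO(X)$. A valuation on $X$ is evaluated on $f\in R_\chi$ by taking an invariant power of $f$.

Perturb the minimizer of Fact~\ref{fact:vol}(c) on the cover to a $G$-invariant divisorial valuation $\xi$, scaled so that $A(\xi)=1$. Put
\[
S=\operatorname{gr}_\xi R,\qquad Y=\Spec S .
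\]
We call the degree in $S$ the \emph{weight}, and write $S_{\le\lambda}$ and $S_{\chi,\le\lambda}$ for the parts of $S$ and $S_\chi$ of weight at most $\lambda$. The cone $Y$ is klt. It is the irreducible and reduced central fiber of a Cohen--Macaulay degeneration of $\Spec R$ over $\bA^1$, so $K_Y\sim0$. A homogeneous generator $\Omega$ of $\omega_Y$ has weight $A(\xi)=1$. The weights generate a group $\frac1l\bZ$.

Apply Lemma~\ref{lem:izumi} to the minimizers on $\Spec R$ and on $Y$. If the perturbation is small enough, we get
\begin{equation}\label{eq:alpha}
\lct(f)\ge c/\xi(f)
\end{equation}
for every nonzero $f$ in the maximal ideal of $R$, and for every homogeneous $f\in S$ of positive weight. So it is enough to find an invariant function of small positive weight.

Here is the plan. Suppose that there is no such function. We start from $\xi$ and modify it at most $n$ times in dimension, each time making it integral on a larger space of rational functions. In the end it is integral on all of $\bC(X)$ and has small log discrepancy, which contradicts the bound on $\mld_x(X)$. A modification can fail only if some $S_\chi$ contains too many functions of low weight. Two estimates exclude this. In the first steps the values are moved all the way to zero, and we need that $S_\chi$ grows very slowly (Proposition~\ref{prop:inv}). In the later steps they are moved to a nearby integer found by the box principle, and we need a doubling property of the Hilbert function (Proposition~\ref{prop:tower}).

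\subsection{The Hilbert function}

Let $V=\Proj S[x_0]$, where $x_0$ has weight $1/l$, and let $H=V\setminus Y$. For a divisorial valuation $u$ of $\bC(Y)$ put
\[
a(u)=A_{V,-\Div\Omega}(u),\qquad h(u)=l\cdot u(H),\qquad a_\lambda=a+\lambda h .
\]
We also write $h$ for the ample divisor $lH$ and its pullbacks. The function $a$ is integral on divisors, and $a_\lambda$ is a CY function with nef part $\lambda h$ for rational $\lambda\ge0$. Since $\Div\Omega=-(l+1)H$, we have $a_1=A_{V,H}$.

Away from the vertex, $(V,H)$ is the quotient of $(Y\setminus0)\times(\bA^1,0)$ by $\bG_m$. So it is plt, and $a_\lambda>0$ for $\lambda>1$. For the same reason, \eqref{eq:alpha} shows that $(V,H+\frac c\lambda(\Div f+\lambda h))$ is lc if $f$ is homogeneous of weight $\lambda$. Degenerating a function to its top part, we get the same for any $f$ of top weight $\lambda$. Therefore
\begin{equation}\label{eq:global}
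-\lambda h(u)\le u(f)\le C\lambda\,a_1(u)\qquad\text{for }0\ne f\in S_{\le\lambda}.
\end{equation}

Call a divisor $u$ a \emph{log pole} if $a(u)=0$. As $a$ is integral and $a+h\ge0$,
\begin{equation}\label{eq:pole}
\lambda\ge2,\ \ a_\lambda(u)<\eps\le1\quad\Longrightarrow\quad u\text{ is a log pole and }h(u)<\eps/\lambda .
\end{equation}
For $0\le\kappa\le1/2$ let $\cS_\kappa$ be the set of log poles with $h(u)\le\kappa$, and put
\[
S(\kappa)=\{f\in S: u(f)\ge0\text{ for all }u\in\cS_\kappa\}.
\]
The members of $\cS_\kappa$ have log discrepancy less than $1$ for the klt log Fano pair $(V,(1-\eta)H)$, $0<\eta\ll1$. So $\cS_\kappa$ is finite, and $S(\kappa)$ is a $G$-stable graded subalgebra, with $S(0)=S$.

Extract $\cS_\kappa$. The section ring of the strict transform of $H$ is $S(\kappa)[x_0]$. Running the MMP for this divisor, we get a contraction of Fano type varieties
\[
W\to\bar Z=\Proj S(\kappa)[x_0]\ \supset\ Z=\Spec S(\kappa).
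\]
Every horizontal prime divisor of $W$ lies on $Y$ or belongs to $\cS_\kappa$. Thus, if $\dim Z>0$ and $1\le\lambda\le1/\kappa$, the function $a_\lambda$ has a discriminant $b_\lambda$ on $\bar Z$.

Let $H'=\bar Z\setminus Z$ and $h'=l\cdot\Div(x_0)$ on $\bar Z$. Then $b_\lambda\le1$ on the prime divisors of $Z$, and $b_\lambda\le(\lambda-1)h'$ at $H'$. So on a small $\bQ$-factorialization $T$ of $\bar Z$,
\begin{equation}\label{eq:neg}
b_\lambda(w)\le A_T(w)-w(H')+(\lambda-1)h'(w).
\end{equation}

The following is an analogue of Minkowski's second theorem for the ring $S$; compare the asymptotic statement in \cite{AI}.

\begin{Proposition}\label{prop:tower}
There are numbers $0<\kappa_1\le\dots\le\kappa_m=c_0$, with $m\le n+1$, and cones $Y=Z_0\to Z_1\to\dots\to Z_m=\mathrm{pt}$, with $Z_j=\Spec S(C_j\kappa_j)$ for $0<j<m$, such that:
\begin{enumerate}
\item $\bC(Z_j)$ is generated by the functions on $Z_j$ of weight at most $C/\kappa_{j+1}$;
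\item $S_{\le c/\kappa_j}\subset\cO(Z_j)$ for $0<j<m$;
\item with $d_j=\dim Z_{j-1}-\dim Z_j$, for all $\lambda>0$,
\[
c\prod_j(1+\kappa_j\lambda)^{d_j}\le\dim S_{\le\lambda}\le C\prod_j(1+\kappa_j\lambda)^{d_j}.
\]
\end{enumerate}
Here $c_0$ and the $C_j\ge1$ depend only on $n$.
\end{Proposition}

\begin{proof}
The constants $C_j$ will not depend on $c_0$, which is chosen small at the end. Put $\kappa_0=0$, $C_0=1$. Suppose that $Z=Z_j$ has been constructed. Let $\kappa'=\kappa_{j+1}$ be the minimum of $c_0$ and of $h(u)$ over the log poles $u$ that are nontrivial on $\bC(Z)$. If $Z$ is a point, we stop.

Otherwise let $\delta=\delta(1/C_j)<1$ be given by Lemma~\ref{lem:lift}. Let $T_1\to T$ extract all divisors with $A_T<\delta/2$. Then $T_1$ is $\delta/2$-lc and of Fano type. By \eqref{eq:neg}, Lemma~\ref{lem:lift} and \eqref{eq:pole}:
\begin{itemize}
\item[$(*)$] if $2\le\lambda\le1/(C_j\kappa')$ and a component $w$ of $h'$ on $T_1$ has $\lambda h'(w)\le\delta/2$, then there is a log pole $u$ over $w$ with $h(u)<1/(C_j\lambda)$.
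\end{itemize}
For $\lambda=1/(C_j\kappa')$ there is no such $u$. So all components of $h'/\kappa'$ on $T_1$ have coefficient at least $c$, and Fact~\ref{fact:B}(c) gives (1). If $\kappa'=c_0$, we stop.

Suppose $\kappa'<c_0$. Let $w_0$ be the divisor over $T$ induced by a log pole with $h=\kappa'$. Then $b_1(w_0)\le\kappa'$. By \eqref{eq:global}, $w_0(D)\le Ct\kappa'$ whenever $0\le D\sim_\bQ th'$. If $K_{T_1}+th'$ is pseudo-effective, then \eqref{eq:member}, applied to $b_1$ and $L=h'$, yields such a divisor in the class $(t+2)h'$ with $w_0(D)\ge\delta/2-\kappa'$. Hence $K_{T_1}+th'$ is not pseudo-effective for $t=c/\kappa'$.

Run the MMP for this divisor, viewed as a $\delta/2$-lc pair by taking a general member of $th'$. It ends with a Mori fiber space whose general fiber $F$ is a $\delta/2$-lc Fano variety with $-K_F-th'|_F$ ample. By Fact~\ref{fact:B}(a), the horizontal components of the pushforward of $h'$ have coefficients at most $C\kappa'$. By $(*)$ they are dominated by members of $\cS_{C_{j+1}\kappa'}$, for a suitable $C_{j+1}\ge C_j$. A function in $S(C_{j+1}\kappa')$ therefore has no poles on $F$, and is constant there. Thus $\dim Z_{j+1}<\dim Z_j$, and the construction ends.

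Part (2) follows from \eqref{eq:global}, because $u(f)$ is an integer. The lower bound in (3) follows from (1) by counting monomials in $n$ algebraically independent functions.

For the upper bound, take a resolution $\tilde V$ of $V$ that maps compatibly to projective models of all the $Z_j$. Let $F_0\subset\dots\subset F_m=\tilde V$ be the fibers through a very general point. We restrict $a$ and $h$ to these fibers by restricting the sub-pair and the divisor that define them. Put $\lambda_j=1/(C_j\kappa_j)$. We claim that for $0<j<m$,
\begin{equation}\label{eq:width}
u(D)\le C\kappa_j\,a_{\lambda_j}(u)\quad\text{if }0\le D\sim_\bQ h|_{F_j}\text{ and $u$ is a divisor over }F_j .
\end{equation}

Let $W$ be the model constructed above for $Z_j$. On it, take the sum of the members of $\cS_{C_j\kappa_j}\setminus\cS_{C_{j-1}\kappa_{j-1}}$. Its Iitaka field over the generic point of $Z_j$ is $\bC(Z_{j-1})$, since vertical poles over $Z_j$ can be cleared by functions on $Z_j$. Running its MMP, we get a contraction $F'\to Q$ of Fano type varieties. Here $F'$ is birational to $F_j$, and $Q$ is birational to a fiber of $Z_{j-1}\to Z_j$. The prime divisors of $F'$ come from $Y$ or from $\cS_{C_j\kappa_j}$.

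For $0<s\le1$, both $b=a_{\lambda_j}$ and $b'(u)=a_{\lambda_j}(u)-s\lambda_ju(D)$ are effective CY functions on $F'$. Since $a_1,h\ge0$, we have $\kappa_{j-1}a_{\lambda_{j-1}}\le C\kappa_ja_{\lambda_j}$. So by \eqref{eq:width} for $j-1$, $b'$ is positive over the generic point of $Q$ if $s$ is a small constant. (For $j=1$ there is nothing to check.)

By \eqref{eq:pole} and the definition of $\kappa_j$, we have $a_{\lambda_j}\ge1/C_j$ on all divisors over $V$ that are nontrivial on $\bC(Z_{j-1})$. This passes to the general fiber $F_j$, as one sees on a log resolution. Lemma~\ref{lem:lift} gives $b_Q\ge c$. Lemma~\ref{lem:compare} on $Q$ then gives $(1-s')b+s's b'+s'(1-s)b\ge0$ on all divisors over $F'$, for a constant $s'>0$. This is \eqref{eq:width}.

Apply \eqref{eq:width} to the blowup of $F_{j-1}$ in $F_j$, for which $a=d_j$ and $h=0$. For $j=m$ use \eqref{eq:global} instead. It follows that a nonzero section of $\lfloor\lambda h\rfloor$ on $F_j$ vanishes along $F_{j-1}$ to order at most $C\kappa_j\lambda$. The normal bundle of $F_{j-1}$ in $F_j$ is trivial, so
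\[
h^0(F_j,\lfloor\lambda h\rfloor)\le C(1+\kappa_j\lambda)^{d_j}\,h^0(F_{j-1},\lfloor\lambda h\rfloor).
\]
Multiplying these inequalities finishes the proof.
\end{proof}

Put $\gamma(\lambda)=\max_\chi\dim S_{\chi,\le\lambda}$, and let $r(\lambda)$ be the number of characters that occur in $S_{\le\lambda}$. Since $S$ is a domain, part (3) gives, for $t\ge1$,
\[
\gamma(t\lambda)\,r(\lambda)\le\dim S_{\le(t+1)\lambda}\le Ct^n\dim S_{\le\lambda}\le Ct^n\gamma(\lambda)\,r(\lambda).
\]
Hence
\begin{equation}\label{eq:double}
\gamma(t\lambda)\le Ct^n\gamma(\lambda).
\end{equation}

\subsection{Generators and invariants}

The first statement is a polynomial form, for the cones $Z_j$, of the bounded generation in \cite{XZ3}. We let two points collide, in the spirit of Angehrn and Siu \cite{AS}.

\begin{Lemma}\label{lem:gen}
Let $Z=Z_j$ have dimension $k\ge1$, and suppose that $\bC(Z)$ is generated by functions on $Z$ of weight at most $N$, where $N\ge1$. Then the algebra $\cO(Z)$ is generated in weights at most $CN^k$.
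\end{Lemma}

\begin{proof}
For small $\eta>0$ the function $b=b_{1+\eta}$ is positive and effective on $\bar Z$. Its nef part plus $h'$ is nef and big, hence ample plus an arbitrarily small effective divisor. Taking a general member, we get an ordinary klt pair $(Z,\Delta)$ with $b/2\le A_{Z,\Delta}\le b$. Thresholds and volumes below refer to this pair at the vertex.

By \eqref{eq:global}, $w(f)\le C\lambda A_{Z,\Delta}(w)$ for $f$ of weight at most $\lambda$. There are at least $c(\lambda/N)^k$ independent functions of such weight, so for $\lambda\gg0$ one of them has $w(f)\ge c\lambda/(N\vol(w)^{1/k})$. Thus $\hvol\ge cN^{-k}$. Also $A_{Z,\Delta}(\xi)\le1$, so $\lct(f)\le1/\mu$ if $f$ is homogeneous of weight $\mu$.

Let $w$ be a divisor centered at the vertex, and let $f$ be homogeneous of weight $\mu\ge1$ with $w(f)=w(\fm)=e$. We claim that $\mu\le CN^k$.

Using a curve transversal to $w$ and a ramified cover of it, choose two maps $\sigma,\sigma'$ from a germ $(\Gamma,0)$ of a smooth curve to $Z$. We require that they send $0$ to the vertex and the generic point to the smooth locus, and that $\ord_\sigma f=\ord_\sigma\fm=e<\ord_{\sigma'}\fm$. Let $I$ be the ideal of the union of their graphs in $Z\times\Gamma$, and let $\tau$ be a parameter on $\Gamma$. Then $f\notin I|_{\tau=0}$. Indeed, if $f+\tau F\in I$, then
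\[
f(\sigma)-f(\sigma')=\tau\bigl(F(\sigma',\tau)-F(\sigma,\tau)\bigr)
\]
would have order greater than $e$.

Let $\fb_i$ be the restriction of the symbolic power $I^{(i)}$ to $\tau=0$. These ideals form a graded family, and by flatness $\fb_i$ has colength $2\binom{i+k-1}k$. Fix $i$ so large that the multiplicity of $\fb_i$ is at most $3i^k$. The graphs have codimension $k$, so $\cJ((I^{(i)})^{k/i})\subset I$. The restriction theorem \cite[\S9.5]{La} gives $f\notin\cJ(\fb_i^{k/i})$.

So there is a divisorial valuation $u$ centered at the vertex with
\[
1=u(f)+A_{Z,\Delta}(u)\le\tfrac ki\,u(\fb_i).
\]
Then $\vol(u)\le3k^k$. Lemma~\ref{lem:izumi} with $s=1/\mu$ gives $cN^{-k}\le C/\mu$, which is the claim.

Let $\fa$ be the ideal generated by the homogeneous functions of positive weight at most $\mu_0=CN^k$. By the claim, $\fa$ is $\fm$-primary, so $\cO(Z)$ is integral over the algebra that these functions generate. A homogeneous function of weight greater than $k\mu_0$ thus lies in the integral closure of $\fa^k$. Since $Z$ has rational singularities, this closure is contained in $\fa$ by the Brian\c con--Skoda theorem \cite{LT}.
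\end{proof}

\begin{Proposition}\label{prop:inv}
For every $\lambda\ge C$ there is $L$ with $\lambda^4\le L\le\lambda^K$ for which one of the following holds:
\begin{enumerate}
\item $S_{0,\le L}\ne\bC$;
\item $\dim S_{\chi,\le L}\le\sqrt L$ for every $\chi$ with $S_{\chi,\le\lambda}\ne0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $K_1$ be a large constant, to be fixed below. There are at most $n+1$ numbers $1/\kappa_j$. So we can choose $N\in[\lambda,\lambda^K]$ such that none of them lies between $N^{1/2}$ and $N^{2K_1^{n+1}}$. By Proposition~\ref{prop:tower}, there is $Z=Z_j$ whose function field is generated in weights at most $N$, and whose ring contains every function of weight at most $N^{K_1^{n+1}}$. If $Z$ is a point, (2) holds with $L=N^4$. Assume $k=\dim Z\ge1$. Below, exponents written $O(1)$ depend on $n$ but not on $K_1$.

By Lemma~\ref{lem:gen}, $\cO(Z)$ has homogeneous semi-invariant generators $g_\alpha$ of weight $N^{O(1)}$. Applying \eqref{eq:global} along a general fiber of $Y\to Z$, we see that a function of weight at most $\mu$ vanishes to order at most $C\mu$ at a general point of $Z$. So $\dim\cO(Z)_{\le\mu}\le C\mu^k$ for $\mu\ge1$.

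Choose a valuation $\nu$ of $\bC(Z)$ with value group $\bZ^k$. Let $M$ be the group, of rank $k$, generated by the pairs $m(f)=(\nu(f),\chi_f)$ for homogeneous semi-invariant $f\in\cO(Z)$. Functions with distinct $m(f)$ are linearly independent. If $m(f_1),\dots,m(f_k)$ have rank $k$, every coset of their span contains some $m(f)$. Counting monomials, we get
\[
[M:\langle m(f_1),\dots,m(f_k)\rangle]\le C\prod\wt(f_i).
\]
We can choose $\nu$ so that $k$ algebraically independent generators $g_1,\dots,g_k$ have independent values. Let $e=N^{O(1)}$ be the corresponding index. By Cramer's rule and the last inequality,
\[
e\,m(f)=\sum_{i=1}^kc_i(f)\,m(g_i),\qquad c(f)\in\bZ^k,\quad|c(f)|\le N^{O(1)}\wt(f).
\]

Let $\Lambda=\{c\in\bZ^k:\sum c_i\chi_{g_i}=0\}$, and let $U(y)$ be the real span of the vectors of $\Lambda$ of length at most $y$. Choose $N_1\in[N,N^{K_1^n}]$ with $U(N_1)=U(N_1^{K_1})$. Call this space $U$, and put $L=N_1^{K_1/2}$. By the Farkas lemma and Cramer's rule there are two cases.

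In the first case, a nontrivial combination $\sum n_\alpha c(g_\alpha)$, with integers $n_\alpha\ge0$ of sum $N_1^{O(1)}$, lies in $\Lambda$. Then $\prod g_\alpha^{en_\alpha}$ is invariant of weight $N_1^{O(1)}$, and (1) holds if $K_1$ is large.

In the second case, there is a linear form $\phi$ of norm $N_1^{O(1)}$ that vanishes on $U$ and is at least $1$ on every $c(g_\alpha)$. Let $f_0\in S_{\chi,\le\lambda}$ be homogeneous and nonzero, and let $f\in S_{\chi,\le L}$ be a monomial in the generators. Then $c(f)-c(f_0)$ lies in $\Lambda$ and has length at most $N_1^{K_1}$, so it lies in $U$. Hence $f$ has at most $\phi(c(f_0))=N_1^{O(1)}$ factors. So $S_{\chi,\le L}$ is concentrated in weights $N_1^{O(1)}$ and has dimension $N_1^{O(1)}$. This gives (2) if $K_1$ is large.
\end{proof}

\subsection{Moving a valuation}

We return to $X$. From now on, valuations of $\bC(X)$ are divisorial and centered at $x$, and $A=A_X$. Put
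\[
\theta(u)=\inf_f\frac{u(f)}{\xi(f)},\qquad D(u)=\frac{A(u)}{\theta(u)},
\]
where $f$ runs over the nonzero semi-invariants in the maximal ideal of $R$. The \emph{distortion} $D(u)$ does not change when $u$ is scaled, and $D(\xi)=1$. By \eqref{eq:alpha},
\begin{equation}\label{eq:sandwich}
\theta(u)\,\xi(f)\le u(f)\le CA(u)\,\xi(f).
\end{equation}
By finite generation, $\theta(u)=u(\fa_m(\xi)\cap R_0)/m$ for one fixed divisible $m$.

Next we fix the order in which rational functions will be treated. For $i\ge0$ choose a character at which $\gamma(2^i)$ is attained, and a function $s_i\in R$ of this character with $\xi(s_i)\le2^i$. Let $g_i=s_0\cdots s_i$, with character $\chi_i$. Put $U_{-1}=\bC$, and choose a complement $U_i$ of $\{\xi>2^{i+1}\}$ in $R_{\chi_i}$ that contains $s_iU_{i-1}$. Then $\dim U_i\ge\gamma(2^i)$. Refine the increasing spaces $U_i/g_i$ to a complete flag
\[
\bC=\cL_1\subset\cL_2\subset\dots\subset\bC(X),\qquad\dim\cL_p=p .
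\]
For $\dim U_{i-1}\le p<\dim U_i$ put $\lambda(p)=2^{i+1}$, $g(p)=g_i$, $\chi(p)=\chi_i$. The nonzero elements of $g(p)\cL_{p+1}$ lie in $R_{\chi(p)}$ and have $\xi\le\lambda(p)$. By \eqref{eq:double},
\begin{equation}\label{eq:large}
p\ge c\,\gamma(\lambda(p)).
\end{equation}

Let $\dim(u,p)$ be the dimension of the algebra generated by the initial forms of the elements of $\cL_p$ with respect to $u$. It is nondecreasing in $p$. For large $i$, the initial forms of $U_i$ include any given finite set of initial forms of $R_0$, up to a common factor. So for $p\gg0$ we have $\dim(u,p)=n$, and the values of $u$ on $\cL_p$ generate its value group. We say that $u$ is \emph{integral}, or \emph{trivial}, on $\cL_p$ if these values are integers, or zero.

\begin{Proposition}\label{prop:move}
Let $u$ be integral on $\cL_p$. Write $j=\dim(u,p)$, write $A,\theta,D$ for the invariants of $u$, and write $\lambda,g,\chi$ for those of $p$. With a suitable $C$, put
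\[
\Theta(y)=\frac{n+1}{p}\,\dim S_{j\chi,\,\le y+C\lambda D}.
\]
\begin{enumerate}
\item Let $q\ge p$ satisfy $\dim(u,q)=j$. Suppose that the least common denominator $e$ of the values of $u$ on $\cL_q$ is greater than $2\Theta(D)$. Then there is $u'$ that agrees with $u$ on $\cL_q$, with
\[
A(u')\le A,\qquad D(u')\le D,\qquad\dim(u',q)>j.
\]
\item Let $f\in\cL_{p+1}\setminus\cL_p$ and $w\in\bZ$, and suppose that $\delta=|u(f)-w|>0$. Let $E\ge\Theta(E\delta/\theta)$ be a positive integer with $A+E\delta\le1$. Then there is $u'$ that agrees with $u$ on $\cL_p$, with
\[
A(u')\le A+E\delta,\qquad D(u')\le D+E\delta/\theta,
\]
such that either $\dim(u',p)>j$, or $u'(f)=w$ and the initial form of $f$ is transcendental over those of $\cL_p$, with $\dim(u',p+1)>j$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1. The setting.} In (1), replace $u$ by $eu$; we scale back at the end. Choose a basis $1=f_1,\dots,f_q$ of $\cL_q$ with linearly independent initial forms, whose first $p$ members span $\cL_p$. Put $w_i=u(f_i)$, $\psi_i=f_i/t^{w_i}$ for a new variable $t$, and $\beta=0$.

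In (2), define $\psi_1,\dots,\psi_p$ in the same way. Put $q=p+1$, $\beta=E\delta$, and $\psi_q=(f/t^w)^{\pm1}$, with the sign of $u(f)-w$.

Extend $u$ to $X\times\bA^1$ by $u(\sum h_bt^b)=\min(u(h_b)+b)$. Let $\zeta$ be its center under $\psi\colon X\times\bA^1\dashrightarrow(\bP^1)^q$, and let $\zeta_0$ be the projection of $\zeta$ to the first $p$ factors. Both have dimension $j$. In (2), $\zeta=\zeta_0\times\{0\}$ and $u(\psi_q)=\delta$. In (1), the $e$-th roots of unity, acting on $t$, act faithfully on $\zeta$ and trivially on $\zeta_0$. So $[\bC(\zeta):\bC(\zeta_0)]\ge e$.

The variety $\zeta_0$ is nondegenerate in $\bP^{p-1}$, so its degree is at least $p-j\ge p/(n+1)$. Let $\phi_1,\dots,\phi_j$ be general linear combinations of $\psi_1,\dots,\psi_p$, and let $\bF=\bC(\phi_1,\dots,\phi_j)$. Then $u$ is trivial on $\bF$, and
\begin{equation}\label{eq:degree}
p/(n+1)\le[\bC(\zeta_0):\bF]<\infty .
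\end{equation}

\emph{Step 2. The non-klt divisors.} For a valuation $v$ centered on $X\times\bA^1$, put $\rho(v)=\min(\theta(v),\theta\cdot v(t))$. This is the order of $v$ along a rational power of an ideal cosupported at $(x,0)$. Put
\[
\tilde A(v)=A_{X\times\bA^1,\{t=0\}}(v)+\tfrac12\bigl(v(t)-\rho(v)/\theta\bigr),\qquad\alpha=(A+\beta)/\theta .
\]
Then $\tilde A(v)>0$, $\tilde A(v)\ge A(v|_X)$, $\tilde A(u)=A$ and $\rho(u)=\theta$.

Take a log resolution $W\to X\times\bA^1$ of these data on which $u$ is a multiple of a prime divisor, and on which $\psi$ and $(1:\phi_1:\dots:\phi_j)$ are morphisms. For $s\ge0$ put
\[
P_s=\sum_{v\subset W}\bigl(\lceil\tilde A(v)-s\rho(v)\rceil-1\bigr)\,v .
\]
Over $X\times\bA^1$, the divisor $P_s-K_W$ is a klt boundary plus a nef divisor, so Kawamata--Viehweg vanishing applies to it. Write $P_\alpha=P^+-P^-$ with $P^\pm$ effective and without common components. Then $P^+\le P_0$, and each component $v$ of $P^-$ has $\tilde A(v)\le\alpha\rho(v)$.

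Suppose that $\psi(v)$ strictly contains $\zeta$ for some component $v$ of $P^-$. As $\rho(v)>0$, we can scale $v$ so that $v(t)=1$, and $u'=v|_X$ is centered at $x$. It satisfies $A(u')\le A+\beta$ and $D(u')\le\alpha$. The $\psi_i$ that are units at $\zeta$ are units for $v$. A relation among the initial forms of the corresponding $f_i$ for $u'$ gives an equation of $\psi(v)$, hence of $\zeta$. This proves the conclusion of (1). In (2), either the projection of $\psi(v)$ to the first $p$ factors has dimension greater than $j$, or $\psi(v)=\zeta_0\times\bP^1$. These are the two alternatives stated. It remains to show that such a $v$ exists.

\emph{Step 3. Extending functions.} Suppose that there is no such $v$. Let $W_\bF$ be the generic fiber of $W\to\bP^j$. The part of $P^-|_{W_\bF}$ that maps to the generic point of $\zeta$ is then a union of connected components. We have $H^1(W_\bF,P_\alpha)=0$, so the sections of $P^+$ on $P^-|_{W_\bF}$ extend to $W_\bF$.

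Let $F$ be in the local ring of $(\bP^1)^q$ at $\zeta$. Extend the section equal to $F(\psi)$ on these components and to $0$ on the others. We obtain
\begin{equation}\label{eq:approx}
h\in H^0(W_\bF,P_0)\qquad\text{with}\qquad u(h-F(\psi))>\alpha\theta-A=\beta .
\end{equation}

Let $\mathcal H$ be the pullback of the hyperplane at infinity of $\bP^j$, and let $\Gamma=H^0(W,P_0+j\mathcal H)$. The divisors $P_0+i\mathcal H$, $i\ge0$, have no higher direct images on $X\times\bA^1\times\bP^j$ and no higher cohomology. By Castelnuovo--Mumford regularity, the direct image of $P_0+j\mathcal H$ is globally generated. Hence $H^0(W_\bF,P_0)=\bF\cdot\Gamma$.

\emph{Step 4. Counting.} For $B\ge0$ let $N(B)$ be the dimension over $\bF$ of $\bF\cdot\Gamma$ modulo the elements with $u>B$. It is at most the dimension over $\bC$ of $\Gamma$ modulo such elements.

An element of $\Gamma$ has $u>-A$. Looking at the prime divisors of $X\times\bA^1$, we see that it has the form
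\[
g^{-j}\sum_bh_bt^b,\qquad h_b\in R_{j\chi},\quad b\ge-j\max_{i\le p}w_i .
\]
If a term has value in $(-A,B]$, then by \eqref{eq:sandwich}
\[
u(h_b)\le B+j\max_{i\le p}u(gf_i)\le B+C\lambda A .
\]
For a given $u(h_b)$ there are at most $\lceil A+B\rceil$ such $b$. Since $u\ge\theta\xi$, we get
\begin{equation}\label{eq:count}
N(B)\le\lceil A+B\rceil\,\frac p{n+1}\,\Theta(B/\theta).
\end{equation}

In (1), take $B=A$. By \eqref{eq:approx}, every element of $\bC(\zeta)$ is the residue of an element of $\bF\cdot\Gamma$. Multiplying by $1,t,\dots,t^{\lfloor A\rfloor}$ and using \eqref{eq:degree}, we get $N(A)\ge(1+\lfloor A\rfloor)\,ep/(n+1)$. So $e\le2\Theta(D)$, a contradiction.

In (2), take $B=\beta$. By \eqref{eq:approx}, the initial forms of $\bF\cdot\Gamma$ include those of $\psi_q^i$, for $0\le i\le E$, multiplied by any element of $\bC(\zeta_0)$. So $N(\beta)\ge(E+1)p/(n+1)$, and $E+1\le\Theta(E\delta/\theta)$. This is again a contradiction.
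\end{proof}

\begin{Proposition}\label{prop:round}
There are constants $P_0$ and $K_0\ge\dots\ge K_n$ with the following property. Let $P\ge P_0$ be an integer, and let $u$ be integral on $\cL_p$, with
\[
\dim(u,p)\ge j,\qquad D(u)\le P,\qquad A(u)\le P^{-K_j},\qquad\lambda(p)\ge P^{K_j}.
\]
Then $\mld_x(X)\le1/P$.
\end{Proposition}

\begin{proof}
We use descending induction on $j$, so we may assume $\dim(u,p)=j$. Put $E=P^{n+1}$. Whenever $D\le P$, \eqref{eq:double} and \eqref{eq:large} give, in the notation of Proposition~\ref{prop:move},
\begin{equation}\label{eq:theta}
2\Theta(y)\le CP^n\le E\qquad\text{for }y\le\lambda P .
\end{equation}

If $j=n$, apply Proposition~\ref{prop:move}(1) with $q\gg0$. Its conclusion is impossible, so $eu$ is integral on $\bC(X)$ for some $e\le E$. It is then a positive integer multiple of a divisor, and $\mld_x(X)\le EP^{-K_n}$. We take $K_n=n+2$.

Let $j<n$, and let $q$ be maximal with $\dim(u,q)=j$. If the denominator $e$ of $u$ on $\cL_q$ exceeds $E$, replace $u$ by the valuation given by Proposition~\ref{prop:move}(1). Either $\dim(u,p)$ increases, and we are done by induction, or $q$ decreases. So we may assume $e\le E$. Replace $(u,p)$ by $(eu,q)$. Now there is $f\in\cL_{p+1}$ whose initial form is transcendental over those of $\cL_p$.

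Write $K'=K_{j+1}$ and put
\[
P_1=5EP,\qquad\rho=10E^2P_1^{K'},\qquad P_2=\rho P,\qquad Q=2EP_2^{K'} .
\]
Choose $K_j\ge K'$ such that $P^{K_j}\ge EQ^2$. Replacing $u$ by an integer multiple, we may assume that $A=A(u)$ lies in $[Q^{-2}/2,Q^{-2}]$. Write $\|\cdot\|$ for the distance to $\bZ$. We claim that there are an integer $r\ge1$ and an index $i\in\{1,2\}$ such that $\delta=\|ru(f)\|$ satisfies
\begin{equation}\label{eq:dirichlet}
rA+E\delta\le P_i^{-K'},\qquad P\cdot\frac{rA+E\delta}{rA}\le P_i .
\end{equation}

By the box principle, there is $1\le r_0\le Q$ with $\delta_0=\|r_0u(f)\|\le1/Q$. If $r_0A+E\delta_0\le\rho r_0A$, take $r=r_0$ and $i=2$. Otherwise $E\delta_0\ge\rho r_0A/2$, and we take $r=r_0\lfloor1/\delta_0\rfloor$. Then $\delta\le\delta_0$ and
\[
\delta_0/4\le A/(2\delta_0)\le rA\le2E/\rho .
\]
So $rA+E\delta\le5E\cdot rA\le10E^2/\rho$, and \eqref{eq:dirichlet} holds with $i=1$.

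If $\delta=0$, put $u'=ru$. If $\delta>0$, let $u'$ be given by Proposition~\ref{prop:move}(2) for $ru$. That proposition applies by \eqref{eq:theta}, because $E\delta/\theta(ru)\le P_i\le\lambda(p)$. In both cases $u'$ is integral on $\cL_{p'}$ and $\dim(u',p')>j$, for $p'=p$ or $p+1$. Moreover
\[
D(u')\le P_i,\qquad A(u')\le P_i^{-K'},\qquad\lambda(p')\ge P_i^{K'} .
\]
By induction, $\mld_x(X)\le1/P_i\le1/P$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\eps=\min\{1,\mld_x(X)\}$. Start with $u=\xi|_X$ and $P=\max(P_0,\lceil2/\eps\rceil)$. Then $D(u)\le P$ and $\mld_x(X)>1/P$.

Let $p$ be maximal such that $u$ is trivial on $\cL_p$. Every small multiple of $u$ is integral on $\cL_p$, so Proposition~\ref{prop:round} shows that $\lambda(p)<P^{K_0}$. Apply Proposition~\ref{prop:inv} with $\lambda'=C\lambda(p)P$, for a large $C$. We get a number $L$ with $\lambda'^4\le L\le P^K$.

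Suppose that its second alternative holds. Choose $f\in\cL_{p+1}$ with $\delta=|u(f)|>0$. By \eqref{eq:sandwich}, $\delta/\theta(u)\le\lambda'$. Put $E=\lceil(n+1)\sqrt L\rceil$, so that $(E+1)\lambda'\le L$. The character $j\chi(p)$, where $j=\dim(u,p)$, is that of $g(p)^j$ and so occurs in weight at most $\lambda'$. Hence $\Theta(E\delta/\theta(u))\le E$. Scale $u$ down until $A(u)+E\delta\le1$, and apply Proposition~\ref{prop:move}(2) with $w=0$.

We get a valuation $u'$ with $D(u')\le L$ that is trivial on some $\cL_{p'}$ with $\dim(u',p')>j$. Replace $(u,P)$ by $(u',\lceil L\rceil)$ and repeat. This can happen at most $n$ times. So the first alternative of Proposition~\ref{prop:inv} occurs, with $L\le C\eps^{-K}$. It gives $f\in\fm_x$ with $\xi(f)\le C\eps^{-K}$. Thresholds do not change under the index one cover, so \eqref{eq:alpha} yields $\lct(X;\fm_x)\ge\lct(f)\ge c\,\eps^K$.
\end{proof}

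The remaining reduction follows the pattern of \cite[\S9]{Bi4} and \cite{Ch2}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $Z$ is affine. By Bertini's theorem it is enough to prove that $A_{X,B}(E)\ge c\,\eps^KE(\fm_z)$ for all divisors $E$ over $z$.

Replace $B$ by $(1-\eta)B+\eta\Theta$, where $(X,\Theta)$ is klt and log Fano over $Z$, and let $\eta\to0$ at the end. Then add a general member of $-(K_X+B)$ with small coefficients. After halving $\eps$, we may thus assume that $(X,B)$ is klt and $K_X+B\sim_\bR0$ over $Z$.

Let $t$ be the largest number such that $A_{X,B}(E)-tE(\fm_z)\ge\eps/2$ for all divisors $E$ over $z$. Equality holds for some $E_0$, so $t\ge\eps/(2\mu)$, where $\mu=E_0(\fm_z)$. It is enough to show that $\mu\le C\eps^{-K}$.

Add to $B$ general members of $\fm_z$ with small coefficients of sum $t$. The new pair is klt, its log discrepancies over $z$ are at least $\eps/2$, and equality holds at $E_0$. Extract $E_0$ and pass to the anticanonical model $X'$ over $Z$. Then $X'$ is klt and $-K_{X'}$ is ample over $Z$. Moreover $A_{X'}\ge\eps/2$ on the divisors over $z$, and $A_{X'}(E_0)\le1$. Replacing $X'$ by $X'\times\bP^1$, we may assume $\dim X'>\dim Z$.

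For a divisible $l$, consider
\[
\hat X=\Spec\bigoplus_{i\ge0}H^0(X',-ilK_{X'}).
\]
It is obtained from a line bundle over $X'$ by contracting the zero section $X'_0$ to $Z$. The crepant pullback of $K_{\hat X}$ has coefficient $1-1/l$ along $X'_0$. So $\hat X$ is klt of dimension at most $d+2$, and $\mld_o(\hat X)\ge\eps/2$ at the point $o=z\in Z\subset\hat X$.

Extend $E_0$ monomially to the line bundle, giving $X'_0$ the value $\mu$. This valuation has log discrepancy at most $1+\mu/l$ on $\hat X$ and value at least $\mu$ on $\fm_o$. By Theorem~\ref{thm:local}, $c\,\eps^K\mu\le1+\mu/l$. Letting $l\to\infty$ completes the proof.
\end{proof}

\section{Miscellaneous remarks}

The two constants in Theorem~\ref{thm:main} have different origins. The boundedness results of Fact~\ref{fact:B} enter only through Proposition~\ref{prop:tower}, where they are applied with parameters that depend on the dimension alone. So they affect $c$, for which we have no explicit value, but not $K$. The exponent comes from the elementary choices in Propositions~\ref{prop:inv} and~\ref{prop:round} and can be computed from them.

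That exponent is very large, and we make no claim that it is close to the truth. Toric fibrations over a curve \cite{Ch1} force $K\ge2^{d-1}$, and it is natural to expect that $2^{d-1}$ is the correct value in general. Our argument loses in two places: it looks for long gaps between scales in Proposition~\ref{prop:inv}, and it pays a factor $D^n$ for the distortion in \eqref{eq:theta}.

Finally, since the argument is logically independent of \cite{OA}, it gives another proof of Conjecture~\ref{conj}. By \cite[Theorem 1.6]{Ch2}, it also gives another proof of the boundedness of klt complements.

\begin{thebibliography}{BCHM}

\bibitem[AB]{AB} V. Alexeev and A. Borisov, \emph{On the log discrepancies in toric Mori contractions}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem[Am1]{Am1} F. Ambro, \emph{On toric Fano fibrations}, arXiv:2212.13862.

\bibitem[Am2]{Am2} F. Ambro, \emph{Mld versus lct near zero}, arXiv:2506.18507.

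\bibitem[AI]{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[AS]{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem[Bi1]{Bi1} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).

\bibitem[Bi2]{Bi2} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[Bi3]{Bi3} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023).

\bibitem[Bi4]{Bi4} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BC]{BC} C. Birkar and Y. Chen, \emph{Singularities on toric fibrations}, arXiv:2010.07651.

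\bibitem[BZ]{BZ} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES 123 (2016).

\bibitem[Ch1]{Ch1} B. Chen, \emph{Effective bound for singularities on toric fibrations}, arXiv:2311.00985.

\bibitem[Ch2]{Ch2} B. Chen, \emph{Boundedness of klt complements on Fano fibrations over surfaces}, arXiv:2403.01154.

\bibitem[Cu]{Cu} S. D. Cutkosky, \emph{Multiplicities associated to graded families of ideals}, Algebra Number Theory 7 (2013).

\bibitem[Fi]{Fi} S. Filipazzi, \emph{On a generalized canonical bundle formula and generalized adjunction}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020).

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LX]{LX} C. Li and C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).

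\bibitem[LT]{LT} J. Lipman and B. Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c con--Skoda about integral closures of ideals}, Michigan Math. J. 28 (1981).

\bibitem[Liu]{Liu} Y. Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. 154 (2018).

\bibitem[OA]{OA} OpenAI, \emph{Uniform Cartier sections for Fano type contractions}, preprint, September 2026, github.com/openai/math.

\bibitem[Ta]{Ta} S. Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. 128 (2006).

\bibitem[XZ1]{XZ1} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem[XZ2]{XZ2} C. Xu and Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).

\bibitem[XZ3]{XZ3} C. Xu and Z. Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, preprint, 2024.

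\bibitem[Zh]{Zh} Z. Zhuang, \emph{On boundedness of singularities and minimal log discrepancies of Koll\'ar components, II}, Geom. Topol. 28 (2024).

\end{thebibliography}

\end{document}
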